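\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\qedsymbol}{\rule{2mm}{2mm}}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\HH}{\mathcal H}
\newcommand{\D}{\mathbb D}
\newcommand{\Df}{\mathscr D}
\newcommand{\Ss}{\mathcal S}
\newcommand{\K}{\mathcal K}
\newcommand{\CC}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\En}{\mathcal E}
\newcommand{\p}{\mathbf p}
\newcommand{\1}{\mathbf 1}
\newcommand{\Nabla}{\boldsymbol\nabla}
\newcommand{\paral}{/\kern-0.55ex/}
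\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}
\title{Elliptic regularity for differential forms on path spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Hodge decomposition of Elworthy and Li for $L^2$ $H$-one-forms on the path space of a compact Riemannian manifold is extended to forms of every degree and Sobolev spaces of every order, with the full gain of derivatives. In positive degree the Hodge--Kodaira Laplacian is an isomorphism of $\D^{2,k+2}$ onto $\D^{2,k}$, Gaffney's inequality holds, and the cylindrical forms are a core. Yet its symbol is not scalar unless the manifold is flat, so there is no Weitzenb\"ock formula of the usual kind. Exponential weights in time are used instead.
\end{abstract}

\section{Introduction}

{\bf Background.} Let $M$ be a compact connected Riemannian manifold. Give the space $C_{x_0}M$ of continuous paths $[0,T]\to M$ from $x_0$ its Brownian motion measure. The classical Hodge theorem has two halves. One is an orthogonal decomposition of the $L^2$ forms. The other says that the components of a form are as differentiable as the form itself, and have potentials with one derivative more. On flat Wiener space both follow from Shigekawa's formula $\triangle^q=\nabla^*\nabla+q$, \cite{Sh}; see Fang--Franchi \cite{FF} for paths on Lie groups with a flat connection. Our subject is the second half for $C_{x_0}M$.

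When $M$ is curved, the Bismut tangent spaces $\HH$ are not closed under Lie brackets, Cruzeiro--Malliavin \cite{CM}, and their exterior powers do not give a de Rham complex. Elworthy and Li \cite{EL00,EL08} replace $\wedge^q\HH$ by the image $\HH^q$ of $\overline{\wedge^qT\I}$, the conditional expectation of the exterior power of the derivative of an It\^o map. Sections of $(\HH^q)^*$ are called $H$-$q$-forms. They show that $\HH^2=(\1+Q)\wedge^2\HH$ for an operator $Q$ built from the curvature, and obtain a Hodge decomposition of the $L^2$ $H$-one-forms. They also show that two-forms with one derivative in $L^2$ lie in the domain of $d^*$. A decomposition for two-forms is described in \cite{ICM}. Elworthy and Yang \cite{EY} later proved that $L^2$ harmonic one-forms vanish and that $\triangle^1$ has a spectral gap.

These results do not identify the domain of the Laplacian, or say that the Hodge components of a differentiable form are differentiable. Even for functions, essential self-adjointness and the agreement of weak and strong derivatives are posed as problems in \cite{ICM,EL07}. In \cite{EY} a formula for the derivative of the divergence of an anticipating vector field is asked for, as a step towards a Weitzenb\"ock identity. For the adapted case see Cruzeiro--Fang \cite{CF97,CF01}.

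\medskip
{\bf Main Results.} We identify $\HH^q$ isometrically with the $q$-th exterior power of the $L^2$ tangent bundle. The damped Markovian connection $\Nabla$ then acts on $H$-$q$-forms, as suggested for $q=2$ in \cite[\S9E]{EL08}. Let $\D^{2,k}_q$, with norm $\|\cdot\|_k$, be the space of $H$-$q$-forms with $k$ covariant derivatives in $L^2$.

The main result, Theorem \ref{main}, holds for all $M$ and $T$, all degrees $q\ge1$ and all orders $k\ge0$. It gives the Hodge decomposition
\begin{equation}\label{i1}
\D^{2,k}_q=d\,\D^{2,k+1}_{q-1}\oplus d^*\,\D^{2,k+1}_{q+1},
\end{equation}
the isomorphism
\begin{equation}\label{i2}
\triangle^q=dd^*+d^*d:\ \D_q^{2,k+2}\longrightarrow\D_q^{2,k},
\end{equation}
and the inequalities of Gaffney type
\begin{equation}\label{i3}
C^{-1}\|\phi\|_{k+1}\le\|d\phi\|_k+\|d^*\phi\|_k\le C\|\phi\|_{k+1}.
\end{equation}
These apply to weak solutions which are only assumed to be in $L^2$. In particular $\Dom(\bar d)\cap\Dom(\bar d^*)=\D^{2,1}_q$, and $\triangle^q$ is essentially self-adjoint on cylindrical forms. Closability of $d$ and exactness of the complex in all degrees, and the uniqueness statements for functions, are obtained on the way.

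The starting point is a formula valid for anticipating forms of any degree,
\begin{equation}\label{i4}
d\phi=\Nabla\wedge\phi-\Nabla^*(\CC\phi),
\end{equation}
where $\CC$ is an explicit bounded bundle map built from the curvature, Theorem \ref{structure}. It yields the commutation formula asked for in \cite{EY}, Proposition \ref{comm}. The second term of (\ref{i4}) has the same order as the first. Because of this (\ref{i3}) cannot be sharpened to a Weitzenb\"ock identity: for $q\ge1$ the operators $\triangle^q$ and $\Nabla^*\Nabla$ have the same symbol only if $M$ is flat, Theorem \ref{noW}.

Nor are the commutators which arise of lower order. However, the leading part of a commutator with differentiation at time $s$ is controlled by derivatives at times after $s$. It therefore becomes small against the weight $e^{\gamma s}$ when $\gamma$ is large. This observation underlies all our estimates.

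\medskip
\noindent{\bf Organisation.}

\noindent\begin{tabular}{ll}
\S\ref{s2}. & Special It\^o maps and test functions.\\
\S\ref{s3}. & Characterisation of $\HH^q$ and of the exterior derivative.\\
\S\ref{s4}. & Multipliers.\\
\S\ref{s5}. & A core for a weighted Ornstein--Uhlenbeck operator.\\
\S\ref{s6}. & Regularity for coercive operators.\\
\S\ref{s7}. & $H$-$q$-forms: Gaffney's inequality and Hodge decomposition.\\
\S\ref{s8}. & The symbol of the Hodge--Kodaira Laplacian.
\end{tabular}

\medskip
\noindent{\it List of symbols.}
\begin{itemize}\itemsep0pt
\item[] $G$ --- any separable Hilbert space. Operators are tensored with identities without mention.
\item[] $|\cdot|$, $\|\cdot\|$ --- pointwise norm, $L^2$ norm.
\item[] $w$ --- the weight $w(t)=e^{\gamma t}$, $\gamma\ge1$, or multiplication by it.
\item[] $\1_{>s}$ --- multiplication by the indicator of $(s,T]$.
\item[] $C$, $C_\gamma$ --- constants, of which only the second kind may depend on $\gamma$.
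\end{itemize}

\section{Special It\^o maps and test functions}\label{s2}

{\bf A.} Take $X:M\times\R^m\to TM$ inducing the metric and the Levi-Civita connection, as in \cite[\S3]{EL08}. The gradient system of an isometric embedding will do. Use $X(x)^*$ to regard $T_xM$ as a subspace of $\R^m$. Then $X(x)$ is an orthogonal projection $\Pi(x)$, the connection is $\Pi\circ d$, and its curvature form is $\Omega=\Pi\,d\Pi\wedge d\Pi$. The symmetric matrix $d\Pi(v)$ interchanges the images of $\Pi$ and $\Pi^\perp=\1-\Pi$. For $X^i=\Pi e_i$ we have $\nabla_vX^i=\Pi\,d\Pi(v)e_i$. Repeated indices are summed.

Let $B$ be the canonical Brownian motion on $C_0\R^m$, with filtration $\F_t$ and conditional expectations $\E_t$. The solution of $dx_t=X(x_t)\circ dB_t$ from $x_0$ defines the It\^o map $\I$. It generates a $\sigma$-algebra $\F^{x_0}$, and functions on $C_{x_0}M$ are identified with $\F^{x_0}$-measurable functions. Set $P=\E\{-|\F^{x_0}\}$ and $\Pi_t=\Pi(x_t)$.

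Let $\tilde\paral_t\in O(m)$ be parallel translation for the connection $\Pi\circ d\circ\Pi+\Pi^\perp\circ d\circ\Pi^\perp$. By \cite{ELL}, see \cite[\S3]{EL08},
$\Pi_tdB_t=\tilde\paral_td\tilde B_t$ and $\Pi^\perp_tdB_t=\tilde\paral_td\beta_t$,
where $\tilde B$ is a Brownian motion with the same filtration as $x$, and $\beta$ is an independent one. Thus $\beta$ is a Brownian motion for $\F_t\vee\F^{x_0}$, the operators $P$ and $\E_t$ commute, and for adapted $u$
\begin{equation}\label{filter}
P\int_0^Tu_t\cdot dB_t=\int_0^TPu_t\cdot\Pi_tdB_t .
\end{equation}

Identify the Cameron--Martin space with $H=L^2([0,T];\R^m)$. Let $W^{(n)}_t$ be the damped parallel translation of $n$-vectors, with covariant derivative $-\frac12\mathcal R^nW_t^{(n)}$, and let $W_t=W^{(1)}_t$. By \cite{ELL} the Weitzenb\"ock curvature is $\mathcal R^n=\sum_a\Ric_a-2\sum_{a<b}(\nabla X^i)_a(\nabla X^i)_b$, the subscripts showing which factor is acted on. So for $v^a=T\I(h^a)$ It\^o's formula gives, as in \cite[\S4]{EL08} for $n=2$,
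\begin{multline}\label{bismut}
v^1_t\wedge\dots\wedge v^n_t\\
=W^{(n)}_t\int_0^t(W^{(n)}_s)^{-1}\sum_av^1_s\wedge\dots\wedge\big(\nabla_{v^a_s}X^l\,dB^l_s+\Pi_sh^a_s\,ds\big)\wedge\dots\wedge v^n_s .
\end{multline}

{\bf B.} We use the determinant conventions for exterior products and their norms. Those of \cite{EL08} differ by a constant in each degree; see Remark \ref{conv}. Write the interior product with $h\in H$ as $\int h^i_t\iota^i_t\,dt$. This defines $\iota:\wedge^qH\to H\otimes\wedge^{q-1}H$, of norm $\sqrt q$. Its adjoint is written $\varepsilon U=\int\varepsilon^i_tU^i_t\,dt$.

Let $\Pi$ act on $H$ by $(\Pi h)_t=\Pi_th_t$. Its image is the $L^2$ tangent space. Put $\p=\wedge^q\Pi$. Elements fixed by $\Pi$, or by $\p$, are called \emph{tangential}, and those killed by $\Pi$ \emph{normal}.

\medskip
{\bf C.} On $C_0\R^m$ let $\partial$ be the Malliavin derivative and $\delta$ its adjoint. Let $\Df^{p,k}$ be the Sobolev spaces, with intersection $\Df^\infty$. We use the standard theory freely, \cite{Nu}. In particular $\partial$ and $\delta$ are continuous on $\Df^\infty$, and
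\begin{equation}\label{flat}
\delta(Fu)=F\delta u-\langle\partial F,u\rangle_H,\qquad\partial_s\delta u=u_s+\delta\partial_su .
\end{equation}
The flat exterior derivative $d_0=\varepsilon\partial$ satisfies $\iota_td_0+d_0\iota_t=\partial_t$.

Let $\K$ be the closure in $\Df^\infty$, degree by degree, of the pull backs by $\I$ of smooth cylindrical forms. It is a differential algebra. Its elements are tangential, since $T\I=T\I\circ\Pi$. Its degree zero part $\Ss$ will be our space of test functions. The closed span of $\Ss\cdot G$ in $\Df^\infty(G)$ is written $\Ss(G)$, or again $\Ss$. By (\ref{flat}),
\begin{equation}\label{inside}
\delta(Fu)=F\delta u\qquad\text{if $F\in\Ss$ and $u$ is normal.}
\end{equation}

Extend the Weitzenb\"ock curvature by zero to the whole exterior algebra $\wedge\R^m$, and use it to damp $\wedge\tilde\paral_t$. This gives $Z_t\in GL(\wedge\R^m)$ extending all the $W_t^{(n)}$. It solves a linear It\^o equation
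\begin{equation}\label{Z}
dZ_t=\mathsf a_i(x_t)Z_t\,(\Pi_tdB_t)^i+\mathsf a_0(x_t)Z_t\,dt
\end{equation}
with smooth coefficients, and $\zeta_t=(x_t,Z_t)$ stays in a fixed compact subset of $M\times GL(\wedge\R^m)$.

By a \emph{coefficient} we mean a finite sum of compositions of operators of two kinds: non-random bounded operators between Hilbert spaces, and multiplications $U_t\mapsto f(\zeta_t)U_t$ on spaces $L^2([0,T];G)$, with $f$ smooth. For example $\Pi$ and $\p$ are coefficients.

\begin{lemma}\label{integrals}
If $u:[0,T]\to\K$ is adapted and piecewise continuous, then $\int u\,dt$ and $\int u\,(\Pi dB)^i$ are in $\K$. Each $f(\zeta_t)$ is in $\Ss$. Coefficients act continuously on $\Df^\infty$ and preserve $\Ss$.
\end{lemma}
\begin{proof}
Riemann sums for such integrals converge in $\Df^\infty$, by the continuity of $\delta$. Write the one-form $\langle X^i,-\rangle$ as a finite sum $\sum g\,df$. Then $(\Pi_tdB_t)^i=\sum g(x_t)\big(d[f(x_t)]-\frac12\Delta f(x_t)dt\big)$, so $\int_0^t\Pi\,dB$ is a limit of cylindrical functions. The first assertion follows. The Picard iterates for (\ref{Z}) are therefore in $\Ss$. They converge in $\Df^\infty$, so $f(\zeta_t)\in\Ss$. Multiplication by $f(\zeta_\cdot)$ is continuous because $\sup_t|\partial^kf(\zeta_t)|$ has all moments. Approximation of $f(\zeta_\cdot)$ by step processes shows that it preserves $\Ss$.
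\end{proof}

{\bf D.} On $\Ss$ set $D=P\partial$, with formal adjoint $D^*=P\delta$. This is the damped gradient. Indeed let $J_t$ be the derivative of the flow at $x_0$, and put $J^s_t=J_tJ_s^{-1}$, $W^s_t=W_tW_s^{-1}$. Then
\[
\partial_sf(x_t)=\1_{s<t}\,df\circ J^s_t\Pi_s,\qquad D_sf(x_t)=\1_{s<t}\,df\circ W^s_t\Pi_s .
\]
In particular $D\Pi$ and $D\p$ act as coefficients. Formula (\ref{star}) below is a form of Elworthy and Li's expression for the pull back of a one-form, \cite{EL07}. In it $\delta$ integrates the process $\tau\mapsto(\partial_s\Pi_\tau)D_\tau F$, and similarly elsewhere.

\begin{lemma}\label{gradient}
The operators $D$ and $D^*$ map $\Ss$ continuously into $\Ss$. For $F\in\Ss$ and tangential $U\in\Ss(H\otimes G)$,
\begin{align}
\partial_sF&=D_sF+\delta\big((\partial_s\Pi)DF\big),\label{star}\\
\delta U&=D^*U-\delta\Big(\int_0^T(\partial^i_s\Pi)DU^i_s\,ds\Big).\label{stardiv}
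\end{align}
If $\Xi_n\to0$ in $\Df^\infty$ and $P\Xi_n\in\Ss$, then $\|D^kP\Xi_n\|\to0$ for every $k$.
\end{lemma}
\begin{proof}
It\^o's formula for $W^{-1}J$ and for its inverse gives
\begin{equation}\label{JW}
J^s_t-W^s_t=W_t\int_s^tW_\tau^{-1}\nabla X^iJ^s_\tau\,dB^i_\tau
=J_t\int_s^tJ_\tau^{-1}\nabla X^i\big(dB^i_\tau-\nabla X^id\tau\big)W^s_\tau .
\end{equation}
Apply $df$ and take the anticipating factors inside by (\ref{flat}). The integrands are normal. For $e\in\ker\Pi_\tau$, the derivative $\partial^e_\tau$ kills $df\circ W_t$ and sends $df\circ J_t$ to $df\circ J^\tau_t\nabla X^eJ_\tau$, which accounts exactly for the $d\tau$ term. So for $F=f(x_t)$
\[
\partial_sF-D_sF=\delta\big((\partial_s\Pi)DF\big)=\delta\big((D_s\Pi)\partial F\big).
\]
By the chain rule and (\ref{inside}) this holds for all cylindrical $F$.

Hence $D$ is the restriction to $\Ss$ of the operator
\[
\tilde D_s\Xi=\Pi_s\partial_s\Xi-\delta\big([D_s\Pi,\Pi]\,\partial\Xi\big),
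\]
which is continuous on $\Df^\infty$, as is its adjoint. Since $[D_s\Pi_\tau,\Pi_\tau]$ is skew, for $h\in H$ we have
\begin{equation}\label{ibp}
\tilde D^*(Fh)=F\delta(\Pi h)-\langle\tilde DF,h\rangle_H .
\end{equation}
By Lemma \ref{integrals} both $\tilde D$ and $\tilde D^*$ preserve $\Ss$, and so $\tilde D^*=D^*$ there. This proves the first assertion and (\ref{star}). By duality $D^kP\Xi_n=P\tilde D^k\Xi_n$, which proves the last.

For $U=F\,\Pi h$, formula (\ref{stardiv}) follows from (\ref{flat}), (\ref{ibp}) and (\ref{star}), because $D_\tau\Pi_s=0$ when $s<\tau$. The general case follows by continuity.
\end{proof}

Applying $P$ to the corresponding flat formulae gives $D_s\E_tF=\1_{s<t}\E_tD_sF$. It also gives, for adapted tangential $a\in\Ss$, that $D^*a=\int a\cdot dB$ and
\begin{equation}\label{adapted}
D_s\int_0^Ta_t\cdot dB_t=a_s+\int_s^TD_sa_t\cdot\Pi_tdB_t ,
\end{equation}
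as in \cite{CF97,EY}.

\medskip
{\bf E.} Put $\En(F)=\|\sqrt wDF\|^2$, and let $\En(F,F')$ be the bilinear form. The weight will always be used through the inequality
\begin{equation}\label{volterra}
\int_0^Tw(s)\,\|\1_{>s}U\|^2ds\le\gamma^{-1}\|\sqrt wU\|^2 ,
\end{equation}
valid for $U\in L^2([0,T];G)$ and any $G$.

The integral in (\ref{star}) is an It\^o integral against $\beta$ for the filtration $\F_t\vee\F^{x_0}$. Also $P|J^s_\tau|^2\le C$, by (\ref{JW}) and Gronwall's lemma. Therefore $\|\partial_sF\|^2\le\|D_sF\|^2+C\|\1_{>s}DF\|^2$, as in \cite{AE,EL07}. The flat Skorohod isometry and (\ref{volterra}) now give
\begin{equation}\label{skor}
\|D^*\sqrt wU\|^2\le\|\delta\sqrt wU\|^2\le\|\sqrt wU\|^2+\int_0^Tw(s)\|\partial_sU\|^2ds\le\|\sqrt wU\|^2+C\,\En(U).
\end{equation}

Let $\D^{2,1}$ be the domain of the closure of $D$ in $L^2=\D^{2,0}$, and let $\D^{2,-1}$ be its dual. Set $\D^{2,k+1}=\{F\in\D^{2,1}:DF\in\D^{2,k}\}$, with $\|F\|_k^2=\sum_{j\le k}\|D^jF\|^2$. These are Hilbert norms, and $\|U\|_k^2=\int\|U_t\|_k^2dt$ for functions with values in $L^2([0,T];G)$. So (\ref{volterra}) holds for them too.

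An \emph{operator of order $r$} will mean a finite sum of compositions of coefficients and at most $r$ factors $D$ or $D^*$. Such operators and their formal adjoints preserve $\Ss$. They therefore act \emph{weakly}, that is on the dual of $\Ss$, and identities between them remain true there.

\section{Characterisation of $\HH^q$ and of the exterior derivative}\label{s3}

{\bf A.} Call $\Xi\in\Df^{2,1}(\wedge^qH)$ \emph{basic} if $\Xi$ and $d_0\Xi$ are both tangential. All elements of $\K$ are basic. For a basic form $\Pi^\perp_t\partial_t\Xi=\Pi_t^\perp d_0\iota_t\Xi$. Differentiating $\iota_t\Xi=\Pi_t\iota_t\Xi$ we obtain
\begin{equation}\label{basic}
\Pi^\perp_t\partial_t\Xi=d_0\Pi_t\wedge\iota_t\Xi\qquad\text{for almost all }t .
\end{equation}

Let $\eta$ be an $\F^{x_0}$-measurable $n$-covector at $x_t$. Set $\I_t^*\eta=\eta\circ\wedge^nT\I_t$. For $s\le t$ let $\eta^i_s$ be the interior product of $X^i$ with $\eta\circ W^{(n)}_t(W^{(n)}_s)^{-1}$. Define $\Psi_t(\eta):\wedge^qH\to\wedge^{q+n}H$ to be multiplication by $\eta$ if $n=0$, and otherwise by
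\begin{equation}\label{Psi}
\Psi_t(\eta)=\int_0^t\Big(\varepsilon^i_s\,\Psi_s(\eta^i_s)+(-1)^{n-1}\Psi_s(\Omega^{ij}\wedge\eta^i_s)\,\iota^j_s\Big)ds .
\end{equation}
The recursion terminates, since both terms lower $n+2q$. It involves only the Riemannian structure of $M$. Now define $\CC:\wedge^qH\to H\otimes\wedge^{q+1}H$ by
\[
(\CC\phi)^i_t=\Psi_t(\Omega^{ij})\,\iota^j_t\phi .
\]
This is a coefficient. Indeed each step of (\ref{Psi}) uses only sums of products $f(\zeta_t)g(\zeta_s)$, the operator $\varepsilon$ or $\iota$, and the operator
\begin{equation}\label{kappa}
L^2([0,T];G)\to L^2([0,T]^2;G),\qquad U\mapsto\1_{s<t}U_t,
\end{equation}
or its adjoint.

\begin{lemma}\label{product}
If $\Xi\in\Df^{2,1}(\wedge^qH)$ satisfies (\ref{basic}) at almost all times before $t$, then
$P(\I^*_t\eta\wedge\Xi)=\Psi_t(\eta)P\Xi$.
\end{lemma}
\begin{proof}
We may take $n\ge1$ and the components of $\eta$ in $\Ss$. By (\ref{bismut}) and (\ref{inside}),
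\[
\I_t^*\eta=\int_0^t\varepsilon^i_s\,\I_s^*\eta^i_s\,ds+\delta u,\qquad u^l_s=\1_{s<t}\,\I_s^*(d\Pi^{il}\wedge\eta^i_s),
\]
and $u$ is normal. Test against $\Ss$, and use (\ref{inside}) and then (\ref{basic}), to get
\[
P(\delta u\wedge\Xi)=\int_0^tP(u^l_s\wedge\partial^l_s\Xi)\,ds
=(-1)^{n-1}\int_0^tP\big(\I_s^*(\Omega^{ij}\wedge\eta^i_s)\wedge\iota^j_s\Xi\big)ds .
\]
Since $\iota_sd_0\Pi_{s'}=0$ for $s'<s$, the form $\iota^j_s\Xi$ satisfies (\ref{basic}) before time $s$, for almost all $s$. Induction on $n+2q$ completes the proof.
\end{proof}

{\bf B.} By definition $\HH^q$ has the quotient norm from $\overline{\wedge^qT\I}$. So $\phi\mapsto\bar\phi=\phi\circ\overline{\wedge^qT\I}$ is a fibrewise isometry of $(\HH^q)^*$ into the tangential part of $\wedge^qH$. For cylindrical $\phi$ we have $\bar\phi=P\I^*\phi$. Consider the operator of order one
\begin{equation}\label{d}
d=\p\,(\varepsilon D-D^*\CC)\,\p,\qquad\text{with formal adjoint}\quad d^*=\p\,(D^*\iota-\CC^*D)\,\p .
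\end{equation}

\begin{theorem}\label{structure}
\begin{enumerate}
\item[(i)] For cylindrical $\phi$ the forms $\bar\phi$ lie in $\p\Ss(\wedge^qH)$, and they are dense there for every norm $\|\cdot\|_k$. In particular $\phi\mapsto\bar\phi$ maps $L^2\Gamma(\HH^q)^*$ onto the tangential part of $L^2(C_{x_0}M;\wedge^qH)$.
\item[(ii)] If $\Xi$ is basic then $Pd_0\Xi=dP\Xi$ weakly. In particular (\ref{d}) is the exterior derivative on cylindrical forms.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) The pull back of a cylindrical form is a sum of terms $F\,\I^*_{t_1}df_1\wedge\dots\wedge\I_{t_q}^*df_q$. By Lemma \ref{product}, $P$ sends such a term to $F\,\Psi_{t_1}(df_1)\cdots\Psi_{t_q}(df_q)1\in\Ss$.

For $h=\1_Ie$, with $I$ an interval and $e\in\R^m$, put
\[
\vartheta_h=d_0\delta(\Pi h)-\int_I(d_0\Pi_t)e\cdot\Pi_tdB_t=\Pi h+\int_I(d_0\Pi_t)e\cdot\Pi^\perp_tdB_t .
\]
It lies in $\K$ by Lemma \ref{integrals}. Take $h^1,\dots,h^q$ of this kind with disjoint intervals. Conditioning on $\F_t\vee\F^{x_0}$ at the left end points, starting from the last, we find for $F\in\Ss$
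\[
P(F\,\vartheta_{h^1}\wedge\dots\wedge\vartheta_{h^q})=\p\,(F\,h^1\wedge\dots\wedge h^q).
\]
The right hand sides are total in $\p\Ss(\wedge^qH)$. By the last part of Lemma \ref{gradient} they are limits of forms $\bar\phi$, with $\phi$ cylindrical, in every $\|\cdot\|_k$.

(ii) Let $\chi\in\p\Ss(\wedge^{q+1}H)$. By (\ref{stardiv}) with $U=\iota\chi$,
\[
\langle d_0\Xi,\chi\rangle=\langle\Xi,\delta\iota\chi\rangle
=\langle P\Xi,D^*\iota\chi\rangle-\int_0^T\langle d_0\Pi^{il}_\tau\wedge\partial^l_\tau\Xi,\,D^i_\tau\chi\rangle\,d\tau .
\]
The index $i$ is tangential, so only normal $l$ contribute. By (\ref{basic}) the first entry of the last bracket can be replaced by $\I_\tau^*\Omega^{ij}\wedge\iota^j_\tau\Xi$. By Lemma \ref{product} its conditional expectation is $(\CC P\Xi)^i_\tau$.
\end{proof}

From now on $H$-$q$-forms are identified with tangential $\wedge^qH$-valued functions, and $\D^{2,k}_q$ denotes those in $\D^{2,k}$. For $q=2$ this is the identification by $\1+Q$ of \cite{EL08}. The damped Markovian connection is $\Nabla\phi=\p D\phi=D\phi-(D\p)\phi$, so (\ref{d}) is (\ref{i4}). As $D\p$ is a coefficient, Lemma \ref{bounded} will show that $\Nabla$ and $D$ give the same Sobolev spaces.

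\medskip
{\bf C.} We shall need Yang's Clark--Ocone formula for forms on Wiener space, \cite{Ya}; compare \cite{EY}. Represent a form by its kernel $\Xi(t_1,\dots,t_q)=\iota_{t_1}\cdots\iota_{t_q}\Xi$ on $0=t_0<t_1<\dots<t_q$, and set
\[
(K\Xi)(t_1,\dots,t_{q-1})=\int_{t_{q-1}}^T\E_t\,\Xi(t_1,\dots,t_{q-1},t)\cdot dB_t .
\]
This is a contraction of $L^2$ which raises the order of Wiener chaos by one. For $q\ge1$ and $\Xi\in\Df^\infty$ we have $d_0K\Xi+Kd_0\Xi=\Xi$. Indeed by (\ref{flat}) all terms on the left cancel except $\E_{t_q}\Xi+\int_{t_q}^T\E_t\partial_t\Xi\cdot dB_t$.

The operator $K$ preserves tangential forms, and commutes with $P$ on them by (\ref{filter}). So for $\Xi\in\K$ the form $K\Xi$ is basic. Theorem \ref{structure} then gives
\begin{equation}\label{homotopy}
\langle\phi,\chi\rangle=\langle K\phi,d^*\chi\rangle+\langle Kd\phi,\chi\rangle
\end{equation}
for cylindrical $\phi$ and $\chi\in\p\Ss$ of degree $q\ge1$.

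\medskip
{\bf D.} Let $r^{ij}_\tau(s,t)$ be the $m\times m$ matrix $\iota^j_t\iota^i_s\Psi_\tau(\Omega)1$. By (\ref{Psi}) it vanishes unless $\tau>\max(s,t)$. For each ordering of $s$ and $t$ it is otherwise a sum of products of smooth functions of $\zeta_s$, $\zeta_t$ and $\zeta_\tau$. Let $r^{ij}(s,t)$ act on $H$ pointwise in $\tau$.

\begin{proposition}\label{comm}
For $F\in\Ss(G)$ and $U\in\Ss(H\otimes G)$,
\begin{align}
[D^i_s,D^j_t]F&=D^*\big(r^{ij}(s,t)DF\big)+\big((D^i_s\Pi_t)D_tF\big)^j-\big((D^j_t\Pi_s)D_sF\big)^i,\label{DD}\\
[D^i_s,D^*]U&=-\int_0^TD^*\big(r^{ij}(s,t)DU^j_t\big)dt\notag\\
&\qquad+(\Pi U)^i_s+D^*\big((D^i_s\Pi)U\big)+\int_0^T\big((D^j_t\Pi_s)D_sU^j_t\big)^idt .\label{DDstar}
\end{align}
\end{proposition}
\begin{proof}
Theorem \ref{structure}(ii) for $\Xi=d_0F$ gives $\p\varepsilon DDF=\p D^*\CC DF$. This is the tangential part of (\ref{DD}). The last $\p$ can be dropped, since $D_\tau$ kills $\Pi_s$ and $\Pi_t$ when $\tau>\max(s,t)$. The other two terms come from $\Pi_t^\perp D_sD_tF=(D_s\Pi_t)D_tF$.

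For (\ref{DDstar}) it suffices, by continuity, to take $U=Fh$. Then (\ref{ibp}) and (\ref{adapted}) give
\[
[D^i_s,D^*]U=(\Pi U)^i_s+FD^*\big((D^i_s\Pi)h\big)-\int_0^Th^j_t\,[D^i_s,D^j_t]F\,dt .
\]
Substitute (\ref{DD}) and use $D^*(Fv)=FD^*v-\langle DF,v\rangle_H$ with $v=(D^i_s\Pi)h$.
\end{proof}

In both formulae the first term has order two and involves only $\1_{>s}DF$, or $\1_{>s}DU$. The remaining terms form an operator of order one.

\section{Multipliers}\label{s4}

The derivatives of $\zeta_t$ are unbounded, so multiplication by them costs derivatives. Here we show that differentiating $\zeta_t$ at time $s$ costs only a derivative at times after $s$.

\medskip
{\bf A.} Let $\rho,\theta\ge0$ be functions on $C_{x_0}M$. Say that $\rho$ has \emph{growth $i$} if $\|\rho\|_{L^p}\le Cp^{i/2}$ for all $p\ge2$. Say that $\theta$ is \emph{sub-Gaussian after $s$} if $\E_se^{\theta^2/4}\le2$.

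The logarithmic Sobolev inequality for the damped gradient, \cite{CHL,ELL}, applied to Brownian motion from $x_s$, states that
\begin{equation}\label{lsi}
\E_s\big(g^2\log(g^2/\E_sg^2)\big)\le2\,\E_s|\1_{>s}Dg|^2,\qquad g\in\D^{2,1}.
\end{equation}
We iterate it in the manner of Feissner \cite{Fe}.

\begin{lemma}\label{orlicz}
If $\rho$ has growth $i$ and $\theta$ is sub-Gaussian after $s$, then
\[
\|\rho F\|\le C\|F\|_i,\qquad\|\theta\rho F\|\le C\big(\|\1_{>s}DF\|_i+\|F\|_i\big),
\]
for $F$ in $\D^{2,i}(G)$ and $\D^{2,i+1}(G)$ respectively.
\end{lemma}
\begin{proof}
The entropy inequality and (\ref{lsi}) give $\|\theta g\|^2\le8\|\1_{>s}Dg\|^2+3\|g\|^2$. With $g=|F|$ this settles $i=0$.

Put $\ell(y)=\log(e+y^2)$, $g=|F|\ell(|F|)^{i/2}$ and $\mathsf M_i(F)=\|g\|^2$. In applying the chain rule to $g$ we first truncate $|F|$, and afterwards use monotone convergence. Since $z^2\ell(y)^i\le z^2\ell(z)^i+y^2\ell(y)^i$,
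\begin{equation}\label{Mi}
\|\1_{>s}Dg\|^2\le C\big(\mathsf M_i(\1_{>s}DF)+\mathsf M_i(F)\big).
\end{equation}
Also $\mathsf M_{i+1}(F)\le\E\,g^2\ell(g)\le e+\E\,g^2\log g^2$. So (\ref{lsi}) and (\ref{Mi}), with $s=0$, show by induction that $\mathsf M_i$ is bounded on the unit ball of $\D^{2,i}$.

For $i\ge1$ choose $\epsilon>0$ so that $\exp(\epsilon\rho^{2/i})$ is in $L^2$. Comparing $\ell(|F|)$ with $\frac12\epsilon\rho^{2/i}$ we see that
$\rho^2|F|^2\le Cg^2+C\exp(\epsilon\rho^{2/i})$.
Integrate this, with or without the factor $\theta^2$. In the former case use the bound on $\|\theta g\|$ and (\ref{Mi}). The result follows by homogeneity.
\end{proof}

{\bf B.} We now apply this to the derivatives of $c=f(\zeta_t)$.

\begin{lemma}\label{factor}
For each $i\ge0$, $|D_{s_1}\cdots D_{s_i}D_sc|$ is bounded by a finite sum of products $\theta\rho$, with $\theta$ sub-Gaussian after $s$ and $\rho$ of growth $i$. The number of terms and the constants do not depend on the times. In particular it has growth $i+1$.
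\end{lemma}
\begin{proof}
Consider adapted processes depending on further time parameters. Let $\A_0\subset\A_1\subset\cdots$ be the smallest linear spaces of these with the following properties:
\begin{itemize}\itemsep0pt
\item $\A_0$ contains each $f(\zeta_t)$ and the indicators of inequalities between the times;
\item $\A_i\A_l\subset\A_{i+l}$;
\item $\A_i$ is preserved by stopping at a parameter time and by integration against $d\tau$;
\item integration against $\Pi\,dB$ maps $\A_i$ into $\A_{i+1}$.
\end{itemize}
The Burkholder--Davis--Gundy constant is $O(\sqrt p)$, so elements of $\A_i$ have growth $i$, uniformly in the times.

Differentiate (\ref{Z}) using (\ref{adapted}), and solve by variation of constants. Since $D_s$ of a smooth function of $x_\tau$ is in $\A_0$, we obtain the case $i=0$ of
\[
D_{s_1}\cdots D_{s_i}D_sc=c'+\sum c''\int_s^t\alpha_\tau\cdot\Pi_\tau dB_\tau,\qquad c'\in\A_i,\quad\alpha\in\A_l,\quad c''\in\A_{i-l},
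\]
where the sum is finite and $0\le l\le i$. That case and (\ref{adapted}) imply $D\A_l\subset\A_{l+1}$, and the formula follows for all $i$ by induction.

Let $N$ be one of these stochastic integrals and $\langle N\rangle$ its quadratic variation. Put $\nu=1+\E_s\langle N\rangle$ and $\theta=|N|(\nu+\langle N\rangle)^{-1/2}$. Following de la Pe\~na--Klass--Lai \cite{PKL}, integrate $\E_s\exp(\lambda N-\frac12\lambda^2\langle N\rangle)\le1$ over a centred Gaussian $\lambda$ of variance $1/\nu$. This gives
\[
\E_s\big((1+\langle N\rangle/\nu)^{-1/2}e^{\theta^2/2}\big)\le1 .
\]
By the Cauchy--Schwarz inequality $\theta$ is sub-Gaussian after $s$. Finally $\rho=|c''|(\nu+\langle N\rangle)^{1/2}$ has growth $i$, and for the term $c'$ we take $\theta=1$.
\end{proof}

Combining the two lemmas we have, uniformly in $s$ and $t$,
\begin{equation}\label{mult}
\|(D^ic)F\|\le C\|F\|_i,\qquad\|(D^iD_sc)F\|\le C\big(\|\1_{>s}DF\|_i+\|F\|_i\big).
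\end{equation}
If $c$ is a product of such functions at times up to $t$, then $D_sc=0$ for $s>t$. So (\ref{mult}) and (\ref{volterra}) give
\begin{equation}\label{multE}
\En(cF)\le C\big(\En(F)+w(t)\|F\|^2\big),\qquad F\in\D^{2,1}.
\end{equation}

\section{A core for a weighted Ornstein--Uhlenbeck operator}\label{s5}

To pass from a priori estimates to regularity we need one operator for which $\Ss$ is known to be a core. Let $L=D^*wD$ be the self-adjoint operator of the form $\En$ on $\D^{2,1}(G)$. All constants below are independent of $G$.

\medskip
{\bf A.} Let $\pi$ be the adapted projection, $(\pi b)_t=\E_tb_t$. It commutes with $\Pi$. It also commutes with $L$, since $D_s\E_t=\1_{s<t}\E_tD_s$. For $u\in L^2(C_{x_0}M;G)$ let $Vu$ be the adapted tangential process with $u=\E u+\int(Vu)_t\cdot dB_t$. Then $V^*V=\1-\E$ and $VV^*=\Pi\pi$. Set
\[
S_t=\int_0^tw(s)\,(D^i_s\Pi_t)(D^i_s\Pi_t)\,ds .
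\]
This commutes with $\Pi_t$, and $0\le S_t\le Cw(t)/\gamma$. For tangential $a$ we have $\Pi^\perp_tD_sa_t=(D_s\Pi_t)a_t$. So (\ref{adapted}) gives
\begin{equation}\label{energy}
\En(u,u')=\En(Vu,Vu')+\langle(w-S)Vu,Vu'\rangle .
\end{equation}
This holds first for cylindrical $u,u'$, for which $Vu,Vu'\in\Ss$, and then on $\D^{2,1}$. For cylindrical $F$ and a step function $h$ we have $V^*(Fh)\in\Ss$, by Lemma \ref{integrals}. Hence both $V$ and $V^*$ are bounded on $\D^{2,1}$.

For $a\in\D^{2,1}(H\otimes G)$ set
\begin{align*}
(\Theta a)_t&=D^*\big(w\,(D\Pi_t)a_t\big)-\int_0^tw(s)(D^i_s\Pi_t)D^i_sa_t\,ds,\\
\mathsf N(a)&=\int_0^Tw(t)\big(\En(a_t)+w(t)\|a_t\|^2\big)dt .
\end{align*}
Then $\En(\Pi a,b)-\En(a,\Pi b)=\langle\Theta a,b\rangle$. We claim that
\begin{equation}\label{small}
\|\Theta a\|^2+|\En(a,Sa)|\le C\gamma^{-1}\mathsf N(a).
\end{equation}
For the first term of $\Theta$, apply (\ref{skor}) to $U_s=\sqrt{w(s)}(D_s\Pi_t)a_t$, and then (\ref{multE}). For the second use the Cauchy--Schwarz inequality. For $\En(a,Sa)$ use (\ref{multE}) under the integral defining $S_t$. In each case the factor $\gamma^{-1}$ comes from $\int_0^tw\le w(t)/\gamma$. In particular $\Pi$ preserves $\Dom(L)$, and $[L,\Pi]=\Theta$.

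\begin{lemma}\label{steps}
If $\gamma$ is large enough, then $V$ and $V^*$ preserve $\Dom(L)$, and
\begin{align}
\|(L+\lambda+\tfrac14)Vu\|&\le\|(L+\lambda)u\|,&&\lambda\ge0,\label{stepA}\\
\|(L+\lambda)V^*b\|&\le(1+C_\gamma/\lambda)\,\|(L+\lambda)b\|,&&\lambda\ge1.\label{stepB}
\end{align}
\end{lemma}
\begin{proof}
Let $u\in\Dom(L)$ and $a=Vu$. For $b\in\D^{2,1}$, (\ref{energy}) with $u'=V^*b$ reads
\[
\langle VLu,b\rangle=\En(a,b)-\langle\Theta a,b\rangle+\langle(w-S)a,b\rangle .
\]
So $a\in\Dom(L)$, with $\Pi^\perp La=\Theta a$ and $VLu=\Pi La+(w-S)a$. Put $y=\Pi(L+\lambda+\frac14)a$ and $\nu=w-S-\frac14$. For large $\gamma$ we have $\nu\ge w/2$ and, by (\ref{small}),
\begin{align*}
\|(L+\lambda)u\|^2\ge\|y+\nu a\|^2&\ge\|y\|^2+2\En(a,\nu a)+\|\nu a\|^2\\
&\ge\|y\|^2+(\tfrac14-C\gamma^{-1})\mathsf N(a)\ge\|y\|^2+\|\Theta a\|^2 .
\end{align*}
This is (\ref{stepA}).

For (\ref{stepB}) we may replace $b\in\Dom(L)$ by $\pi b$. By (\ref{energy}), $V^*b\in\Dom(L)$ and $LV^*b=V^*(L+w-S)\Pi b$. With $z=(L+\lambda)b$ we have
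\[
\Pi(L+\lambda)\Pi b=\Pi z+\Theta\Pi^\perp b,\qquad(L+\lambda)\Pi^\perp b=\Pi^\perp z-\Theta b .
\]
By (\ref{small}), $\Theta(L+\lambda)^{-1}$ has norm at most $C_\gamma\lambda^{-1/2}$. Therefore
\[
\|(L+\lambda)V^*b\|\le\|\Pi z\|+C_\gamma\lambda^{-1/2}\|\Pi^\perp z\|+C_\gamma\lambda^{-1}\|z\| .
\]
The first two terms add up to at most $(1+C_\gamma^2/\lambda)^{1/2}\|z\|$.
\end{proof}

{\bf B.} Fix one such $\gamma$. From now on $L$ refers to this choice, its weight is written $w_0$, and $\Lambda=\1+L$. The letters $\gamma$ and $w$ are free again.

\begin{proposition}\label{core}
$\Ss$ is a core for $L$.
\end{proposition}
\begin{proof}
Let $\bar\Ss$ be the closure of $\Ss$ in the graph norm. It contains the constants. It is preserved by $V^*$, by (\ref{stepB}) and because $V^*(Fh)\in\Ss$. For $u\in\Dom(L)$, iteration of $\1=\E+V^*V$ gives
\[
u=\sum_{j<k}V^{*j}\,\E V^ju+R_k,\qquad R_k=V^{*k}V^ku ,
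\]
and the sum is in $\bar\Ss$. By Lemma \ref{steps}, for $k\ge4$,
\[
\|(L+\tfrac k4)R_k\|\le(1+C/k)^k\,\|(L+\tfrac k4)V^ku\|\le e^C\|Lu\| .
\]
So $R_k$ is bounded in the graph norm and tends to zero in $L^2$. It therefore tends weakly to zero in $\Dom(L)$, and $u\in\bar\Ss$.
\end{proof}

\begin{corollary}\label{weak}
If $F$ and its weak derivative $DF$ are in $L^2$, then $F\in\D^{2,1}$.
\end{corollary}
\begin{proof}
Such $F$ form a Hilbert space with squared norm $\|F\|^2+\|\sqrt{w_0}DF\|^2$. An element orthogonal to $\Ss$ in this space is orthogonal in $L^2$ to $\Lambda\Ss$, which is dense.
\end{proof}

\section{Regularity for coercive operators}\label{s6}

\begin{lemma}\label{bounded}
An operator of order $r$ is bounded from $\D^{2,k+r}$ to $\D^{2,k}$ for every $k\ge-1$.
\end{lemma}
\begin{proof}
Let $k\ge0$. By Corollary \ref{weak} it is enough to estimate weak derivatives. For coefficients use Leibniz' rule and (\ref{mult}). For $D$ there is nothing to prove. For $D^*$ the case $k=0$ is (\ref{skor}), and (\ref{DDstar}) gives the step from $k$ to $k+1$. For each of these three kinds of factor the case $k=-1$ follows by duality.
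\end{proof}

{\bf A.} Set
\[
[F]_k=\gamma^{-1/2}\|\sqrt wDF\|_k+e^{\gamma T/2}\|F\|_k .
\]
Write $[D,A]$ for the family $D_sA-AD_s$, with $\sqrt w$ acting on the variable $s$. Call an operator $A$ of order $r$ \emph{tame} if for each $k\ge-1$ there is a constant, independent of $\gamma$, with
\begin{equation}\label{tame}
\|\sqrt w\,[D,A]F\|_k\le C[F]_{k+r},\qquad F\in\D^{2,k+r+1}.
\end{equation}
This implies $[AF]_k\le C[F]_{k+r}$. So sums and compositions of tame operators are tame. A non-random factor commutes with $D$, and only multiplies the constants by its norm. By Proposition \ref{comm}, Lemma \ref{bounded} and (\ref{volterra}), $D$ and $D^*$ are tame. Hence so is $\Lambda$.

\begin{lemma}\label{apriori}
Let $A$ be tame of order $r\ge1$, and let $k\ge-1$. Suppose $\|F\|_{k+r}\le C\|AF\|_k$ on $\D^{2,k+r}$. Then on $\D^{2,k+r+1}$
\[
[F]_{k+r}\le C[AF]_k\qquad\text{and}\qquad\|F\|_{k+r+1}\le C\|AF\|_{k+1}.
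\]
\end{lemma}
\begin{proof}
The hypothesis extends to $H\otimes G$-valued functions by summing over an orthonormal base of $H$. Apply it to $F$ and to $\sqrt wDF$, and use (\ref{tame}), to get
$[F]_{k+r}\le C[AF]_k+C\gamma^{-1/2}[F]_{k+r}$.
For large $\gamma$ the last term can be absorbed. For $\gamma$ in a bounded range the norms $[\,\cdot\,]_k$ are uniformly equivalent, so the first inequality holds for all $\gamma\ge1$. Fixing $\gamma$ gives the second.
\end{proof}

\begin{proposition}\label{model}
$\Lambda:\D^{2,k+2}\to\D^{2,k}$ is an isomorphism for every $k\ge-1$, and $\Ss$ is dense in $\D^{2,2}$.
\end{proposition}
\begin{proof}
For $k=-1$ this is the Riesz representation theorem. Lemma \ref{apriori} then gives $\|F\|_2\le C\|\Lambda F\|$ on $\D^{2,2}$. Since $\Lambda\Ss$ is dense in $L^2$, the case $k=0$ and the density follow.

Next, $[D_s,\Lambda]=[D_s,D^*]w_0D+D^*w_0[D_s,D]$. Substitute from Proposition \ref{comm}. The leading part of the first term contains $D_\tau D_tF$ with $\tau>s$, and we reverse these two derivatives by (\ref{DD}). The result is
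\[
D\Lambda=(\Lambda+\B)D+\B',\qquad(\B U)_s=\B_s(\1_{>s}U),
\]
where $\B'$ and the $\B_s$ are bounded from $\D^{2,k+2}$ to $\D^{2,k}$ for each $k\ge-1$, uniformly in $s$. By (\ref{volterra}), $w^{1/2}\B w^{-1/2}$ has norm at most $C\gamma^{-1/2}$ between these spaces, while $\Lambda$ commutes with the weight. So $\Lambda+\B$ is an isomorphism for each $k$ for which $\Lambda$ is.

Suppose the proposition holds for $k-1$ and $k$, where $k\ge0$. Let $f\in\D^{2,k+1}$ and $F=\Lambda^{-1}f\in\D^{2,k+2}$. Then $DF\in\D^{2,k+1}$ solves $(\Lambda+\B)U=Df-\B'F\in\D^{2,k}$. This equation has a solution in $\D^{2,k+2}$, and only one in $\D^{2,k+1}$. Hence $F\in\D^{2,k+3}$.
\end{proof}

{\bf B.} We can now treat general operators.

\begin{lemma}\label{alltame}
Every operator of order $r$ is tame.
\end{lemma}
\begin{proof}
It remains to prove (\ref{tame}) for multiplication by $c=f(\zeta_t)$, uniformly in $t$. For $k\ge0$, Leibniz' rule and (\ref{mult}) give
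\[
\|(D_sc)F\|_k\le C\sum_{i+l\le k}\big(\|\1_{>s}DD^lF\|_i+\|D^lF\|_i\big).
\]
By (\ref{volterra}) the norm of this in $L^2(w\,ds)$ is at most $C\sum[D^lF]_i\le C[F]_k$, since $D$ is tame.

For $k=-1$ and $F\in L^2$, put $F'=\Lambda^{-1}F\in\D^{2,2}$ and $U=w_0DF'$. By Lemma \ref{apriori}, $[F']_0+[U]_0\le C[F']_1\le C[F]_{-1}$. Since $F=F'+D^*U$,
\[
(D_sc)F=(D_sc)F'+D^*\big((D_sc)U\big)+\int_0^T(D^j_\tau D_sc)U^j_\tau\,d\tau .
\]
Pair the last term with $g\in\D^{2,1}$. By Lemma \ref{factor} the integrand is then bounded by a sum of terms $\|\theta U_\tau\|\,\|\rho g\|$, with $\rho$ of growth one. So Lemma \ref{orlicz} and (\ref{mult}) give
\[
\|(D_sc)F\|_{-1}\le C\big(\|\1_{>s}DF'\|+\|F'\|+\|\1_{>s}DU\|+\|U\|\big).
\]
Now use (\ref{volterra}) again.
\end{proof}

\begin{theorem}\label{coercive}
Let $A$ be an operator of order two on $G$-valued functions which is coercive: $\|F\|_1^2\le C\langle AF,F\rangle$ for $F\in\Ss(G)$. Then $A:\D^{2,k+2}\to\D^{2,k}$ is an isomorphism for every $k\ge-1$.
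\end{theorem}
\begin{proof}
The operators $A_\lambda=(1-\lambda)\Lambda+\lambda A$, $0\le\lambda\le1$, are uniformly tame and satisfy $\|F\|_1\le C\|A_\lambda F\|_{-1}$. Lemma \ref{apriori} and induction give $\|F\|_{k+2}\le C\|A_\lambda F\|_k$ on $\D^{2,k+2}$, uniformly in $\lambda$. By Proposition \ref{model}, $A_0$ is onto $\D^{2,k}$. By the method of continuity so is $A_1$.
\end{proof}

\section{$H$-$q$-forms: Gaffney's inequality and Hodge decomposition}\label{s7}

Fix $q\ge1$. By Theorem \ref{structure} and Proposition \ref{model}, cylindrical forms are dense in $\D_q^{2,k}$ for $k=0,1,2$, and likewise in every other degree. So $d^2=0$ weakly, and (\ref{homotopy}) holds for $\phi,\chi\in\D^{2,1}_q$.

\medskip
{\bf A.} We first change the metric so as to make the curvature term in (\ref{d}) small. Let $\Gamma=\wedge(\sqrt w)$ on $\wedge H$ and $d_\gamma=\Gamma d\,\Gamma^{-1}$. Then
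\[
d_\gamma=\p\big(\varepsilon\sqrt wD-D^*\sqrt w\,\CC_\gamma\big)\p,\qquad
(\CC_\gamma\phi)^i_t=w(t)^{-1}\,\Gamma\Psi_t(\Omega^{ij})\Gamma^{-1}\iota^j_t\phi .
\]

\begin{lemma}\label{weighted}
For $\gamma$ large enough, $\|\phi\|_1\le C_\gamma(\|d_\gamma\phi\|+\|d^*_\gamma\phi\|)$ on $\D^{2,1}_q$.
\end{lemma}
\begin{proof}
Take $\phi\in\p\Ss$. Conjugation by $\Gamma$ multiplies $\varepsilon_s$ by $w(s)^{1/2}$ and $\iota_s$ by $w(s)^{-1/2}$. So the operators $w(t)^{-n/2}\Gamma\Psi_t(\eta)\Gamma^{-1}$ obey the recursion (\ref{Psi}) with the extra kernel $e^{-n\gamma(t-s)/2}$. Thus $\CC_\gamma$ is obtained from $\CC$ by replacing each factor (\ref{kappa}) by a non-random operator of norm at most $\gamma^{-1/2}$. Every term contains such a factor. By Lemma \ref{alltame},
\[
|\CC_\gamma|\le C\gamma^{-1/2},\qquad\En(\CC_\gamma\phi)\le C\gamma^{-1}\En(\phi)+C_\gamma\|\phi\|^2 .
\]
With (\ref{skor}) this gives
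\begin{equation}\label{g1}
\|D^*\sqrt w\,\CC_\gamma\phi\|^2+\|\CC_\gamma^*\sqrt wD\phi\|^2\le C\gamma^{-1}\En(\phi)+C_\gamma\|\phi\|^2 .
\end{equation}

The other parts of $d_\gamma\phi$ and $d_\gamma^*\phi$ are $\p\varepsilon\sqrt wD\phi$ and $\p D^*U$, where $U=\sqrt w\,\iota\phi$. As $D\p$ is bounded, dropping $\p$ changes them by at most $C_\gamma\|\phi\|$. Put $I=\iint\langle D^i_sU^j_t,D^j_tU^i_s\rangle\,ds\,dt$. The anticommutation relations give
\[
\|\varepsilon\sqrt wD\phi\|^2=\En(\phi)-I .
\]
Pairing (\ref{DDstar}) with $U$ gives
\[
\|D^*U\|^2\ge I-C\int_0^T\Big(\int_0^\tau\|D_\tau U_t\|\,dt\Big)^2d\tau-C_\gamma\|\phi\|_1\|\phi\| .
\]
By the Cauchy--Schwarz inequality the squared integral is at most $q\gamma^{-1}w(\tau)\|D_\tau\phi\|^2$. Adding,
\begin{equation}\label{g2}
\|\varepsilon\sqrt wD\phi\|^2+\|D^*U\|^2\ge(1-C\gamma^{-1})\En(\phi)-C_\gamma\|\phi\|_1\|\phi\| .
\end{equation}

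For large $\gamma$, (\ref{g1}) and (\ref{g2}) prove the lemma with an extra term $C_\gamma\|\phi\|$ on the right. That term is removed by (\ref{homotopy}) applied to the pair $\Gamma^{-1}\phi$, $\Gamma\phi$.
\end{proof}

{\bf B.} We now return to the original metric. Put $\triangle^q=dd^*+d^*d$.

\begin{theorem}\label{main}
Let $q\ge1$ and $k\ge0$.
\begin{enumerate}
\item[(i)] $\triangle^q:\D^{2,k+2}_q\to\D^{2,k}_q$ is an isomorphism. If $\phi$ is an $L^2$ $H$-$q$-form with $\triangle^q\phi\in\D^{2,k}$ weakly, then $\phi\in\D^{2,k+2}_q$.
\item[(ii)] An $L^2$ $H$-$q$-form $\phi$ is in $\D_q^{2,k+1}$ if and only if $d\phi$ and $d^*\phi$, taken weakly, are in $\D^{2,k}$. If so, (\ref{i3}) holds.
\item[(iii)] Every $\phi\in\D^{2,k}_q$ has an $L^2$-orthogonal decomposition
\[
\phi=d\alpha+d^*\psi,\qquad\alpha\in\D^{2,k+1}_{q-1},\quad\psi\in\D^{2,k+1}_{q+1},\qquad\|\alpha\|_{k+1}+\|\psi\|_{k+1}\le C\|\phi\|_k .
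\]
\item[(iv)] The closure $\bar d$ of the exterior derivative on cylindrical $q$-forms has domain $\{\phi\in L^2:d\phi\in L^2\text{ weakly}\}$. The operator $\triangle^q$ is essentially self-adjoint on cylindrical forms. Its closure is $\bar d\bar d^*+\bar d^*\bar d$, and the power $k/2$ of this has domain $\D^{2,k}_q$.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix $\gamma$ as in Lemma \ref{weighted} and put $\triangle_\gamma=d_\gamma d_\gamma^*+d_\gamma^*d_\gamma$, $\p^\perp=\1-\p$. The operator $\triangle_\gamma+\p^\perp\Lambda\p^\perp$ is coercive and commutes with $\p$. By Theorem \ref{coercive}, $\triangle_\gamma$ maps $\D^{2,2}_q$ isomorphically onto the $L^2$ forms. So for any $L^2$ form $\phi$ there is an orthogonal decomposition
\[
\Gamma\phi=d_\gamma\alpha+d_\gamma^*\psi,\qquad\|\alpha\|_1+\|\psi\|_1\le C_\gamma\|\phi\| .
\]
From this
\[
\|d^*_\gamma\psi\|^2=\langle\Gamma d\phi,\psi\rangle\le C_\gamma\|d\phi\|_{-1}\|\phi\|,\qquad
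\|\phi\|^2=\langle d^*\phi,\Gamma^{-1}\alpha\rangle+\langle\phi,\Gamma^{-1}d_\gamma^*\psi\rangle .
\]
Together these give an estimate in which the weight no longer appears:
\begin{equation}\label{negative}
\|\phi\|^2\le C\big(\|d\phi\|^2_{-1}+\|d^*\phi\|^2_{-1}\big).
\end{equation}

Now take a new weight $w$ and let $\phi\in\D^{2,1}_q$. Apply (\ref{negative}) to the $H$-valued form $\p\sqrt wD\phi$. Since $\p^\perp D\phi=(D\p)\phi$, and $d$ and $d^*$ are tame,
\[
\|\sqrt wD\phi\|\le C_\gamma\big(\|d\phi\|+\|d^*\phi\|+\|\phi\|\big)+C\gamma^{-1/2}\|\sqrt wD\phi\| .
\]
Take $\gamma$ large and use (\ref{negative}) once more, to obtain $\|\phi\|_1\le C(\|d\phi\|+\|d^*\phi\|)$. So $\triangle^q+\p^\perp\Lambda\p^\perp$ is coercive. By Theorem \ref{coercive}, (\ref{i2}) is an isomorphism for all $k\ge-1$.

Cylindrical forms are dense in $\D^{2,2}_q$, so their image under $\triangle^q$ is dense in $L^2$. Hence an $L^2$ form with $\triangle^q\phi=0$ weakly is zero. This completes the proof of (i), and shows that (i) also holds for $k=-1$.

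For (ii), if $d\phi$ and $d^*\phi$ are in $\D^{2,k}$ then $\|\triangle^q\phi\|_{k-1}\le C(\|d\phi\|_k+\|d^*\phi\|_k)$, and (i) applies. The converse is Lemma \ref{bounded}. For (iii) take $\alpha=d^*(\triangle^q)^{-1}\phi$ and $\psi=d(\triangle^q)^{-1}\phi$.

For (iv), the weak $d$ is a closed extension of the exterior derivative. So $\bar d$ exists in every degree, its domain contains $\D^{2,1}$, and $\bar d^*$ is the weak $d^*$. Suppose $\phi$ and $d\phi$ are in $L^2$, and decompose $\phi$ by (iii). By (ii), $d^*\psi\in\D^{2,1}_q$. Also $d\alpha$ is an $L^2$ limit of exact cylindrical forms. So $\phi\in\Dom(\bar d)$.

Finally $\triangle^q$ on $\D_q^{2,2}$ is symmetric and onto, hence self-adjoint, and cylindrical forms are a core for it. It is contained in the symmetric operator $\bar d\bar d^*+\bar d^*\bar d$, so the two are equal. The domain of its square root is $\D^{2,1}_q$ by (ii), and the higher powers are given by (i).
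\end{proof}

\begin{remark}\label{conv}
(1) The gain of derivatives is the best possible, by Lemma \ref{bounded}. By (iv) the heat semigroup $e^{-t\triangle^q}$, $t>0$, maps $L^2$ into $\bigcap_k\D^{2,k}_q$. For $q=0$, Theorem \ref{coercive} applies directly to $\1+D^*D$.

(2) With the conventions of \cite{EL08} the Laplacian becomes $a\,d^*d+b\,dd^*$ for constants $a,b>0$. This is still coercive, so the theorem is unchanged.

(3) We have not determined how the constants grow with $q$. The density of cylindrical forms in $\D^{2,k}_q$ has been proved, and used, only for $k\le2$.
\end{remark}

\section{The symbol of the Hodge--Kodaira Laplacian}\label{s8}

By (\ref{i3}) the quadratic forms of $\triangle^q$ and $\Nabla^*\Nabla+q$ are comparable. For flat $M$ they are equal, \cite{Sh}. One might hope that in general $\triangle^q-\Nabla^*\Nabla$ is a bundle map, or at least a first order operator, perhaps differentiating along vectors outside $\HH$. Its double commutator with any function would then vanish. This does not happen, whatever the normalisation.

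\begin{theorem}\label{noW}
Let $q\ge1$ and $a,b>0$. Suppose that $[[a\,d^*d+b\,dd^*-\Nabla^*\Nabla,f],f]=0$ on cylindrical $q$-forms for every smooth cylindrical function $f$. Then $M$ is flat.
\end{theorem}
\begin{proof}
By (\ref{d}), $[d,f]=\Sigma(Df)$, where $\Sigma(\xi)\phi=\xi\wedge\phi+\int\xi^i_t(\CC\phi)^i_t\,dt$. For almost every path, the gradients of a countable family of cylindrical functions are dense in $\Pi H$. So the hypothesis implies that almost surely
\[
a|\Sigma(\xi)\phi|^2+b|\Sigma(\xi)^*\phi|^2=|\xi|^2|\phi|^2\qquad\text{for all tangential $\xi$ and $\phi$.}
\]
Let $T'<T$. Take tangential $\xi,\eta$ supported in $[0,T']$, and a tangential unit $(q-1)$-vector $\chi$ supported after $T'$. The operator $\Sigma(\xi)$ involves $\varepsilon_s$ and $\iota_s$ only for $s\le T'$. So the choice $\phi=\eta\wedge\chi$ gives
\[
a|\xi\wedge\eta+c(\xi,\eta)|^2+b\langle\xi,\eta\rangle_H^2=|\xi|^2|\eta|^2,\qquad
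c(\xi,\eta)=\int_0^T\xi^i_\tau\eta^j_\tau\,\Psi_\tau(\Omega^{ij})1\,d\tau .
\]
Now $c(\xi,\eta)=0$ if $\xi=\eta$, or if their supports are disjoint. Hence $a=b=1$, and $|\xi\wedge\eta+c(\xi,\eta)|=|\xi\wedge\eta|$.

Multiply both $\xi$ and $\eta$ by the $N$-th Rademacher function on $[0,T]$. This changes neither $c(\xi,\eta)$ nor $|\xi\wedge\eta|$, while $\xi\wedge\eta$ tends weakly to zero as $N\to\infty$. Therefore $c(\xi,\eta)=0$.

It follows that almost surely $\Psi_\tau(\Omega)1=0$ for almost all $\tau$. Its kernel $r^{ij}_\tau(s,t)$ tends to $\Omega_{x_\tau}(X^i,X^j)$ as $s,t\uparrow\tau$. So the curvature vanishes at $x_\tau$. The law of $x_\tau$ has full support, and $M$ is flat.
\end{proof}

\end{document}
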